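# The Birkhoff–Poritsky conjecture for Kepler billiards, via Lambert's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Kepler billiard in a strictly convex $C^1$ table is chaotic at every sufficiently high energy, unless the table is an ellipse with a focus at the attracting centre. This proves the Keplerian Birkhoff–Poritsky conjecture, and its analogues on the hemisphere and in the hyperbolic plane. For analytic Euclidean tables with positive curvature and nondegenerate farthest points, chaos occurs at all but a discrete set of energies above an explicit convexity threshold.

## 1. Introduction

Let $M$ be the Euclidean plane, the hyperbolic plane, or the open unit hemisphere centred at $O$. Accordingly put $\operatorname{sn}\rho=\rho,\ \sinh\rho$ or $\sin\rho$, and let $\operatorname{cs}=\operatorname{sn}'$ and $\operatorname{ct}=\operatorname{cs}/\operatorname{sn}$. In polar coordinates $(r,\theta)$ about $O\in M$, the Kepler problem has energy
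$$h=\tfrac12|v|^2-\mu\operatorname{ct}r,\qquad \mu>0.$$
Collisions with $O$ are continued by reflection, as in Levi-Civita's regularisation.

A *table* is a relatively compact, strictly convex open set $\Omega\ni O$ with $C^1$ boundary. The phase space $\mathcal P_h$ consists of the strictly inward velocities of energy $h$ at points of $\partial\Omega$. The billiard map $T$ follows the Kepler orbit to its next impact and reflects it elastically. It is defined wherever that impact is transversal, and it is continuous and injective.

A *focused ellipse* is an ellipse with a focus at $O$, possibly a circle centred at $O$. These are the closed curves $\operatorname{ct}r=\alpha_0+\alpha_1\cos(\theta-\theta_0)$. Their billiards are integrable at all energies, with a first integral quadratic in the velocity. This is due to Panov [P] in the plane and to Takeuchi and Zhao [TZ2] in constant curvature.

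The converse was raised in [TZ1]. It is Conjecture 2 of [BBDT] for analytic tables, and Conjecture 2 of [BT] in the following form.

> **Conjecture.** Among bounded, strictly convex planar domains with $C^2$ boundary, the only Kepler billiards which are integrable at all energy levels are the ellipses with the centre of attraction located at one of the foci.

### Previous results

- Barutello, De Blasi and Terracini [BDT] obtained symbolic dynamics at high energy when $r|_{\partial\Omega}$ has two non-antipodal strict local extrema.
- Baranzini, Barutello, De Blasi and Terracini [BBDT] proved the best general result. For *real-analytic* Euclidean tables they obtained symbolic dynamics and analytic non-integrability at high energy, *except* when $O$ is a "focal point of the second kind". They showed that this exception occurs for an infinite-dimensional family of non-elliptic tables.
- Zhao [Z] deduced rigidity at zero energy from the theorem of Bialy and Mironov [BM], under its integrability hypothesis, for walls meeting each focused parabola at most twice.
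- Baranzini and Terracini [BT] proved the analytic form of the two-centre analogue in September 2026. They record the Kepler case as only partially solved.

### New results

Call the billiard *chaotic at energy $h$* if all of the following hold.

**(a)** Some power of $T$ has a compact invariant set that factors continuously onto the full two-shift. In particular, the topological entropy is positive.

**(b)** Some point of $\mathcal P_h$ lies on no compact finite graph invariant under a power of $T$. In particular, $\mathcal P_h$ is not foliated by closed invariant curves, even if points and separatrix graphs are allowed as singular leaves.

**(c)** Every continuous first integral on $\mathcal P_h$ that is real-analytic in the direction of the velocity is constant.

**Theorem 1.** *In each of the three geometries, if $\partial\Omega$ is not a focused ellipse, then the billiard is chaotic at every sufficiently large energy.*

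Thus the conjecture holds whether integrability means an analytic integral, an integral polynomial in the velocity, a foliation of phase space by invariant curves, or zero entropy. A $C^1$ boundary suffices, and so does integrability along a single sequence $h_n\to\infty$.

The second theorem is not restricted to high energies. For a Euclidean table with curvature $\kappa>0$, let $\psi$ be the angle between the radius and the outward normal, and put
$$h_*=\max\Big\{0,\ \max_{\partial\Omega}\Big(\frac{\mu\cos\psi}{2\kappa r^2}-\frac\mu r\Big)\Big\}.$$

**Theorem 2.** *Let $\Omega$ be a real-analytic Euclidean table with $\kappa>0$ that is not a focused ellipse. Suppose the global maxima of $r|_{\partial\Omega}$ are nondegenerate. Then for every $h_1>h_*$ the billiard is chaotic at all but finitely many energies $h\ge h_1$.*

For example, Theorem 2 applies with $h_*=0$ to a unit disc whose centre is at distance in $(0,\frac12]$ from $O$. We make no claim about one prescribed energy, or about weaker notions such as integrability only near the boundary.

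### Method

The key idea is that of Albouy and Zhao [AZ]. In all three geometries, the action of a Kepler arc $AB$ of given energy depends only on $|AB|$ and $|OA|+|OB|$. This gives one explicit generating function for direct, indirect and collision arcs.

We study its Peierls barrier, in the sense of Aubry–Mather theory [M1]. A nonzero barrier produces chaos. If the barrier vanishes at high energies, its leading term gives a constant-perimeter condition, which is essentially the focal condition of [BBDT]. The new point is that the next term forces the ends of the focal chords to be related by a Möbius involution. The two conditions together force a conic.

## 2. Lambert's generating function

Let $h>0$ and $\varepsilon=\mu/(2h)$. After rescaling time,
$$|v|^2=1+2\varepsilon\operatorname{ct}r .$$
Let $\gamma(x)$ be the boundary point with polar angle $x\in\mathbb R$, and let $r(x)$ be its radius. Put $r_0=\min r(x)$ and $R=\max r(x)$. On the hemisphere, fix $R'\in(R,\pi/2)$, consider only radii at most $R'$, and always take $\varepsilon$ small.

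Define
$$F(\rho)=\int_0^\rho\sqrt{1+2\varepsilon\operatorname{ct}\tau}\,d\tau ,$$
with $\rho\le2R'$ on the hemisphere. The function $F$ is increasing and concave. As $\varepsilon\to0$, it tends to the identity uniformly on bounded intervals. Locally uniformly for $\rho>0$,
$$F(\rho)=\rho+\varepsilon\log\operatorname{sn}\rho+\lambda_\varepsilon+O(\varepsilon^2),\tag{1}$$
where $\lambda_\varepsilon$ does not depend on $\rho$.

Take points $A,B\ne O$ with real polar angles differing by $t=\theta_B-\theta_A\in[-2\pi,2\pi]$. Put
$$c=|AB|,\qquad s=\tfrac12(r_A+r_B+c),\qquad d=s-c,\qquad \sigma=\operatorname{sgn}\cos(t/2),$$
and define
$$W(A,B)=F(s)+\sigma F(d).$$

This is the action of a radial arc between the radii $d$ and $s$, passing through collision if $\sigma=1$. Lambert's theorem, in the form of [AZ, Proposition 1.13 and §3], identifies it with the action of an arc from $A$ to $B$. We verify directly the properties we need.

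The half-angle formulas in the triangle $OAB$ read
$$\operatorname{sn}s\,\operatorname{sn}d=\operatorname{sn}r_A\operatorname{sn}r_B\cos^2(t/2),\tag{2}$$
$$\operatorname{sn}(s-r_A)\operatorname{sn}(s-r_B)=\operatorname{sn}r_A\operatorname{sn}r_B\sin^2(t/2).\tag{3}$$
Let $e=\nabla_Br_B$ and $k=\nabla_Bc$. Both are unit vectors.

**Lemma 3.** *For $|t|<2\pi$, the function $W$ is real-analytic, jointly with $\varepsilon>0$. Moreover:*

1. *$|\nabla_BW|^2=1+2\varepsilon\operatorname{ct}r_B$.*
2. *$\partial_tW$ has the sign of $-t$.*
3. *As $\varepsilon\to0$, $\nabla_BW$ tends to $e$ for $|t|\le\pi$ and to $k$ for $\pi\le|t|<2\pi$. The convergence is uniform when the radii stay in a compact set of positive values.*

*Proof.* Analyticity is clear where $c,d\ne0$. The case $c=0$ occurs only at $t=0$. There $W$ is even in $c$, and $c^2$ is analytic. The case $d=0$ occurs exactly at $|t|=\pi$. The substitution $\operatorname{sn}\tau=\zeta^2$ gives $F(d)=G(\sqrt{\operatorname{sn}d})$ for small $d$, with $G$ odd and analytic and $G'(0)>0$. By (2),
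$$\sigma F(d)=G\Big(\sqrt{\operatorname{sn}r_A\operatorname{sn}r_B/\operatorname{sn}s}\ \cos(t/2)\Big).$$
This proves analyticity. It also proves item 2 at $|t|=\pi$, where $\partial_ts=0$. Item 2 holds at $t=0$ by evenness. Elsewhere it follows from $0<F'(s)<F'(d)$ and
$$\partial_tW=\tfrac12\big(F'(s)-\sigma F'(d)\big)\frac{\operatorname{sn}r_A\operatorname{sn}r_B\sin t}{\operatorname{sn}c}.\tag{4}$$

For items 1 and 3 we may assume, by continuity, that the triangle is nondegenerate. Let $\beta$ be its angle at $B$. Then
$$\nabla_BW=F'(s)\frac{e+k}2+\sigma F'(d)\frac{e-k}2.\tag{5}$$
The vectors $(e\pm k)/2$ are orthogonal, with squared lengths
$$\cos^2\frac\beta2=\frac{\operatorname{sn}s\operatorname{sn}(s-r_A)}{\operatorname{sn}r_B\operatorname{sn}c},\qquad \sin^2\frac\beta2=\frac{\operatorname{sn}d\operatorname{sn}(s-r_B)}{\operatorname{sn}r_B\operatorname{sn}c}.$$
The identity $2\operatorname{cs}p\operatorname{sn}q=\operatorname{sn}(p+q)-\operatorname{sn}(p-q)$ now gives
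$$\operatorname{ct}s\,\cos^2(\beta/2)+\operatorname{ct}d\,\sin^2(\beta/2)=\operatorname{ct}r_B.$$
This proves item 1. It also bounds $\operatorname{ct}d\,\sin^2(\beta/2)$, so item 3 follows from (5) and $|F'-1|^2\le2\varepsilon|\operatorname{ct}|$. ∎

**Lemma 4.** *For $A,B\in\partial\Omega$ and $|t|<2\pi$, there is a Kepler arc from $A$ to $B$ with initial velocity $-\nabla_AW$ and final velocity $\nabla_BW$. If $t=0$, it is the radial collision arc. Otherwise it is a gradient line of $W(A,\cdot)$ and monotonically sweeps the angle $t-2\pi\operatorname{sgn}t$. Exchanging $A$ and $B$ reverses it.*

*Proof.* The case $t=0$ is immediate. By symmetry assume $t>0$.

By Lemma 3(1), $W(A,\cdot)$ solves the Hamilton–Jacobi equation, so its gradient line through $B$ is a Kepler orbit. The angular momentum $\partial_tW$ is a negative constant along it, so it stays away from $O$. On the hemisphere, the backward orbit stays in $r<R'$, because the gradient points outward on $r=R'$ by Lemma 3(3).

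Follow the orbit backwards. Then $t$ increases, while $W\ge0$ decreases at rate at least $1$. Hence $t$ reaches $2\pi$ in finite time. The point reached is $A$, since otherwise (4) would give zero angular momentum.

Differentiating Lemma 3(1) with respect to $A$ shows that $\nabla_AW$ is constant along the gradient line. As the moving point tends to $A$, we have $\sigma=-1$ and $s-d\to0$. Formula (5) and its counterpart at $A$ then give $\nabla_AW+\nabla_BW\to0$. This identifies the initial velocity, and the last assertion follows. ∎

Set $S(x,y)=W(\gamma(x),\gamma(y))$, with $t=y-x$. This function is symmetric and continuous for $|t|\le2\pi$. It is $C^1$ for $|t|<2\pi$ and vanishes for $|t|=2\pi$. Put
$$\eta=F(R+r_0)-F(R)>0.$$
Since $F(s)+F(d)\ge F(s+d)$,
$$S(x,y)\ge F(R)+\eta\qquad\text{if }r(x)=R\text{ and }|y-x|\le\pi.\tag{6}$$

Call $\varepsilon$ *admissible* if, whenever $S(x,y)\ge\eta$, the arc of Lemma 4 lies in $\Omega$ except at its ends and is transversal to $\partial\Omega$ there.

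**Lemma 5.** *All sufficiently small $\varepsilon$ are admissible.*

*Proof.* As $\varepsilon\to0$, $S$ converges uniformly and $\eta\to r_0$. So there is a fixed $\delta>0$ such that $S\ge\eta$ implies $|t|\le2\pi-3\delta$ for small $\varepsilon$.

By strict convexity and Lemma 3(3), for small $\varepsilon$ the field $\nabla W(A,\cdot)$ points strictly outward at all boundary points with $|t|\le2\pi-\delta$. Thus, once the arc has swept an angle $\delta$, it can meet $\partial\Omega$ only by crossing outward. It does so at $B$, so this part of the arc lies in $\Omega$ before $B$.

The same argument applies to the reversed arc. The two parts cover the arc, since it sweeps at least $3\delta$. ∎

For admissible $\varepsilon$, every sequence satisfying
$$S(x_i,x_{i+1})\ge\eta,\qquad \partial_2S(x_{i-1},x_i)+\partial_1S(x_i,x_{i+1})=0\tag{7}$$
defines a billiard orbit, because the equation matches the tangential velocities at each impact. The orbit determines the increments $x_{i+1}-x_i$ through the angles swept by its arcs.

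## 3. The barrier

If $r(x)$ is constant, the boundary is a focused ellipse. Otherwise fix a component $(a,b)$ of $\{x:r(x)<R\}$. Then
$$b-a\le2\pi,\qquad r(a)=r(b)=R,\qquad r'(a)=r'(b)=0.$$
Let $\bar x=(a+b)/2$, and define
$$V(x)=F(R)-F(r(x)),\qquad K(x,y)=F(r(x))+F(r(y))-S(x,y),$$
$$L(x,y)=2F(R)-S(x,y)=V(x)+V(y)+K(x,y).$$
We have $V>0$ on $(a,b)$ and $K(x,x)=0$. Concavity of $F$ gives $K\ge0$, because $s+d=r_A+r_B$ and $s\ge\max(r_A,r_B)$.

A *chain* is a sequence $x_0,\dots,x_n$ in $[a,b]$ with $n\ge1$. Its *cost* is $\sum L(x_i,x_{i+1})$. Let $D(x,y)$ be the infimum of the costs of chains from $x$ to $y$, and write $D=D(a,b)$. The *barrier* is
$$\Delta_\varepsilon(\xi)=D(a,\xi)+D(\xi,b)-D\ \ge0,\qquad \xi\in(a,b).$$
Applying (6) to the chain $(a,\bar x,b)$ gives
$$D\le2F(R)-2\eta.\tag{8}$$

Theorem 1 follows from Lemma 5 and the next two propositions.

**Proposition 6.** *If $\Delta_\varepsilon\equiv0$ along a sequence $\varepsilon\to0$, then $\partial\Omega$ is a focused ellipse.*

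**Proposition 7.** *If $\varepsilon$ is admissible and $\Delta_\varepsilon\not\equiv0$, then the billiard is chaotic.*

## 4. Rigidity: proof of Proposition 6

All limits in $\varepsilon$ are taken along the given sequence.

**Step 1. The leading order.** Put
$$P_\varepsilon(x,y)=2V(x)+2V(y)+K(x,y).$$
The function $V$ tends uniformly to $R-r$. The function $K$ tends uniformly to $K_0$, which equals $0$ for $|t|\le\pi$ and $2d$ for $|t|\ge\pi$. By (2), $d$ vanishes to second order at $|t|=\pi$, so $K_0$ is $C^1$ for $|t|<2\pi$.

Let $P_0=\lim P_\varepsilon$, and let $m$ be the minimum of $P_0$ on $[a,\bar x]\times[\bar x,b]$. Then
$$0\le m\le P_0(a,\bar x)<2R.$$

Every chain from $a$ to $b$ has a *crossing step*, meaning a step with $x_j\le\bar x\le x_{j+1}$. For any crossing step,
$$\text{cost}=P_\varepsilon(x_j,x_{j+1})+\sum_{i\ne j,j+1}2V(x_i)+\sum_{i\ne j}K(x_i,x_{i+1}).\tag{9}$$
Thus $D\ge m-o(1)$. If $(x,y)$ minimises $P_0$, the chain $(a,x,y,b)$ has cost $m+o(1)$, since its outer steps have $|t|\le\pi$. Hence $D\to m$.

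**Step 2. Chords of constant perimeter.** Let
$$U=\{x\in(a,\bar x):r'(x)\ne0\}.$$
This open set accumulates at $a$. Fix $x\in U$. Since $\Delta_\varepsilon(x)=0$, there are chains from $a$ to $b$ of cost at most $D+\varepsilon^2$ with some term $x_j=x$.

The value $V(x)$ stays away from zero. So (9) shows that, for small $\varepsilon$, the index $j$ belongs to every crossing step. Since $x<\bar x$, the only crossing step is $(x_j,x_{j+1})$. Therefore $x_i<\bar x$ for $i\le j$ and $x_i>\bar x$ for $i>j$.

By (9) again, $V(x_i)\to0$ uniformly for $i\ne j,j+1$, and $(x,y)$ minimises $P_0$ for every limit point $y$ of $x_{j+1}$.

If $y-x\le\pi$, then $\partial_1P_0(x,y)=-2r'(x)\ne0$, contradicting minimality. Hence $\pi<y-x<2\pi$ and $y>\bar x$. Near $(x,y)$ we have $P_0=4R-2s$.

Also $y<b$. Indeed, $\partial_2s(x,b)=\frac12\partial_tc<0$, so if $y=b$ then decreasing $y$ would decrease $P_0$.

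Thus $(x,y)$ is a critical point of the semiperimeter $s$. The critical value
$$s_*=2R-m/2\in(R,2R]$$
does not depend on $x$. Define the positive $C^1$ function
$$f(\theta)=\frac{\operatorname{sn}(s_*-r(\theta))}{\operatorname{sn}r(\theta)}=\operatorname{sn}s_*\,\operatorname{ct}r(\theta)-\operatorname{cs}s_*.\tag{10}$$
Its derivative vanishes exactly where $r'$ does. Logarithmic differentiation of (3) at the critical point gives
$$\frac{f'(x)}{f(x)}=-\cot\frac{y-x}2,\qquad \frac{f'(y)}{f(y)}=\cot\frac{y-x}2.\tag{11}$$
The first equation determines $y=y(x)$ uniquely. Since $y<b$, the term $x_{j+2}$ exists for small $\varepsilon$, and
$$(x_{j-1},x_j,x_{j+1},x_{j+2})\longrightarrow(a,x,y(x),b).\tag{12}$$

**Step 3. The next order.** The steps $(a,x)$ and $(y,b)$ have $|t|<\pi$. Uniformly near them, (1) and (2) give
$$K=-\varepsilon\log\cos^2(t/2)+O(\varepsilon^2).$$
Near $(x,y)$ we have $P_\varepsilon=4F(R)-F(r_A)-F(r_B)-F(s)+F(d)$. So (1) and (2) give, uniformly there,
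$$P_\varepsilon=P_0+2\lambda_\varepsilon+\varepsilon\big(4\log\operatorname{sn}R-2\log\operatorname{sn}s+\log\cos^2(t/2)\big)+O(\varepsilon^2).$$

The chain $(a,x,y,b)$ bounds $D$ from above. The chains of Step 2 bound it from below, by (9), (12) and $P_0\ge m$. The two bounds agree up to $o(\varepsilon)$:
$$D=m+2\lambda_\varepsilon+\varepsilon\big(4\log\operatorname{sn}R-2\log\operatorname{sn}s_*+2\log Q(x)\big)+o(\varepsilon),$$
where
$$Q(x)=\frac{\big|\cos\frac{y-x}2\big|}{\cos\frac{x-a}2\,\cos\frac{b-y}2}>0,\qquad y=y(x).$$
But $D$ does not depend on $x$. Hence **$Q$ is a positive constant on $U$.**

**Step 4. The conic.** Let $x\to a$ in $U$. Since $f'(a)=0$, (11) gives $y(x)\to a+\pi$. If $b-a<2\pi$, this forces $Q(x)\to0$, a contradiction. So $b-a=2\pi$, and we may take $a=0$ and $b=2\pi$.

Put $u=\tan(x/2)>0$ and $w=-\tan(y/2)>0$. Then $Q=1-uw$. Hence $uw$ equals a constant $q\in(0,1)$, which is the Möbius relation announced in the introduction. It gives
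$$-\cot\frac{y-x}2=\frac{1-uw}{u+w}=\frac{(1-q)u}{u^2+q}=\frac{(1-q)w}{w^2+q}.$$
Let $f_q(\theta)=\sin^2(\theta/2)+q\cos^2(\theta/2)$. Equations (11) become
$$(\log f)'=(\log f_q)'\qquad\text{on }U\cup y(U).\tag{13}$$

The right side is positive on $(0,\pi)$. By continuity of $f'$, the set $U$ is therefore closed in $(0,\pi)$. It is also open and nonempty, so $U=(0,\pi)$. The relation $uw=q$ then gives $y(U)=(\pi,2\pi)$.

By (13) and continuity, $f$ is a constant multiple of $f_q$. By (10), $\operatorname{ct}r$ is an affine function of $\cos\theta$. So $\partial\Omega$ is a focused ellipse. ∎

## 5. Chaos: proof of Proposition 7

We adapt Mather's method of constrained minimisation [M2]. We give the full argument because $T$ need not be differentiable or globally defined.

**Constants.** Fix $\xi$ with $\Delta_\varepsilon(\xi)>0$, and choose $\nu>0$ with
$$5\nu<\min\{\Delta_\varepsilon(\xi),\,2V(\xi),\,\eta\}.$$
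Take a chain $z_0=a,\dots,z_n=b$ of cost less than $D+\nu$. It avoids $\xi$.

Choose $0<\delta<\min(\xi-a,b-\xi)$ such that moving one argument of $L$ by at most $\delta$ changes $L$ by at most $\nu$. Choose $N$ with
$$(N-2)\min_{[a+\delta,b-\delta]}V>\max_{[a,b]^2}L.$$
Put $\ell=N+n-1$, $a_0=a$ and $a_1=b$.

**Constrained sequences.** To $\omega\in\{0,1\}^{\mathbb Z}$ associate a *model sequence* as follows. Starting at index $j\ell$, it has a *rest block* of $N$ terms equal to $a_{\omega_j}$. The next $n-1$ terms are:

- $z_1,\dots,z_{n-1}$, if $(\omega_j,\omega_{j+1})=(0,1)$;
- the same terms in reverse order, if $(\omega_j,\omega_{j+1})=(1,0)$;
- all equal to $a_{\omega_j}$, otherwise.

Constrain each $x_i$ to whichever of $[a,\xi]$ and $[\xi,b]$ contains the $i$-th model term. Call a constrained sequence *minimal* if no change of finitely many terms within the constraints lowers its cost.

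Minimal sequences exist for every $\omega$: minimise on finite windows and pass to a pointwise limit. Minimality is a closed condition, so the set $X$ of pairs $(\omega,x)$ with $x$ minimal is compact.

**Minimal sequences are orbits.** Replacing the $N-2$ inner terms of the $j$-th rest block by $a_{\omega_j}$ would make the cost of that block at most $2\max L$. By minimality and the choice of $N$, the block contains an index $i_j$ with $|x_{i_j}-a_{\omega_j}|\le\delta$.

Let $C_j$ be the cost of the model on $[i_j,i_{j+1}]$. It is zero if $\omega_j=\omega_{j+1}$, and less than $D+\nu$ otherwise. Comparison with the model shows that $x$ costs at most $C_j+2\nu$ on this interval. Moving its two ends to $a_{\omega_j}$ and $a_{\omega_{j+1}}$ gives a chain of cost at most $C_j+4\nu$.

If this chain visited $\xi$, it would cost at least $2V(\xi)$ in the first case and at least $D+\Delta_\varepsilon(\xi)$ in the second. Both are impossible, so no $x_i$ equals $\xi$. Moreover, each step costs at most $D+3\nu$, so $S(x_i,x_{i+1})\ge\eta$ by (8).

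The equation in (7) follows whenever $x_i\ne a,b$. Suppose $x_i=a$. Since $r'(a)=0$, Lemma 3(2) shows that both terms of that equation are nonnegative. One-sided minimality says that their sum is nonpositive, so the equation holds. The case $x_i=b$ is symmetric.

**Proof of (a).** Send $(\omega,x)\in X$ to the phase point of its orbit at index $0$. This map is continuous. Its image $\Lambda$ is compact and satisfies $T^\ell\Lambda=\Lambda$.

Two sequences with the same image differ by a constant multiple of $2\pi$. So either they coincide, and then have the same $\omega$, or they are the constant sequences $a$ and $b$. In both cases the sequence $(\omega_j+\omega_{j+1}\bmod2)_j$ is the same. It therefore defines a continuous surjection $\Lambda\to\{0,1\}^{\mathbb Z}$ intertwining $T^\ell$ with the shift.

**Proof of (b).** Choose a point of $\Lambda$ whose image has a dense orbit under every positive power of the shift. For every $p\ge1$, the closure of its $T^{p\ell}$-orbit has positive entropy. A homeomorphism of a finite graph has zero entropy. So the point lies on no finite graph invariant under $T^p$.

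**Proof of (c).** We use accumulation in a fibre, an argument also used in [BT]. Let $I$ be an integral as in (c). Let $I_a$ be its value at the fixed point given by the constant sequence $a$.

Fix $x_0\in[a,a+\delta]$. Repeat the construction on the indices $i\ge0$, keeping $x_0$ fixed and taking $\omega_0=0$ and $i_0=0$. The same proof yields forward orbits.

If $\omega$ has only finitely many ones, comparison with the model shows that the total cost is finite. Then $V(x_i)\to0$, so $x_i\to a$. By continuity, $I=I_a$ on this orbit.

Different $\omega$ give different initial directions at $\gamma(x_0)$. These directions lie in a compact set of strictly inward directions, because $S(x_0,x_1)\ge\eta$. By analyticity, $I=I_a$ on the whole fibre over $\gamma(x_0)$.

Finally, write any boundary point as $\gamma(y)$ with $|y-a|\le\pi$. By (6), $S(y,x_0)\ge\eta$ for all $x_0\in[a,a+\delta]$ close enough to $a$. The corresponding arcs give a continuum of directions at $\gamma(y)$ on which $I=I_a$. Hence $I=I_a$ on that fibre too. ∎

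This completes the proof of Theorem 1.

## 6. Proof of Theorem 2

Let $J$ be the interval of values of $\varepsilon$ corresponding to $h>h_*$, and let
$$E=\{\varepsilon\in J:\Delta_\varepsilon\equiv0\}.$$

**Step 1. The twist map.** Under the Levi-Civita map $z=w^2$, the Jacobi metric $(1+2\varepsilon/|z|)|dz|^2$ becomes $4(|w|^2+2\varepsilon)|dw|^2$. This is a complete, negatively curved metric on $\mathbb C$.

The geodesic curvature of $\partial\Omega$ in the Jacobi metric has the sign of
$$\kappa-\frac{\mu\cos\psi}{2r^2(h+\mu/r)},$$
which is positive for $h>h_*$. So the lifted table is a strictly convex domain in a Hadamard surface. All arcs of Lemma 4 therefore lie inside the table and are transversal at their ends. In particular, every $\varepsilon\in J$ is admissible.

Transversality and the absence of conjugate points give $S_{12}\ne0$ for $|t|<2\pi$. By Lemma 3(2), $\partial_1S(a,y)$ has the sign of $y-a$, so $S_{12}>0$. Hence
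$$T:\ (x,-\partial_1S(x,y))\longmapsto(y,\partial_2S(x,y))$$
is an analytic area-preserving twist map, depending analytically on $\varepsilon$.

Since $S(x,x)=2F(r(x))$, the trace of $dT$ at each of the fixed points $(a,0)$ and $(b,0)$ is
$$-\frac{S_{11}+S_{22}}{S_{12}}=2-\frac{2F'(R)\,r''}{S_{12}}>2.$$
Both points are saddles with positive eigenvalues. By the twist condition, their eigendirections are not vertical.

Call an analytic function $g$ on $[a,b]$ a *connection* if $g(a)=g(b)=0$, its graph is $T$-invariant, and the induced homeomorphism $\phi$ of $[a,b]$ satisfies $\phi(x)>x$ on $(a,b)$. The graph is then both the right unstable branch of $(a,0)$ and the left stable branch of $(b,0)$.

**Step 2. A connection exists if and only if $\varepsilon\in E$.** Given a connection, put
$$u(x)=-\int_a^xg,\qquad H(x,y)=L(x,y)+u(x)-u(y).$$
Both partial derivatives of $H$ vanish on the curve $y=\phi(x)$, so $H=H(a,a)=0$ there. Moreover,
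$$\partial_1H(x,y)=\partial_1S(x,\phi(x))-\partial_1S(x,y)$$
has the sign of $\phi(x)-y$. Thus $H\ge0$, and every chain from $a$ to $b$ costs at least $u(b)$. Long segments of the $\phi$-orbit of any $\xi$, completed by $a$ and $b$, have costs tending to $u(b)$. So $\Delta_\varepsilon\equiv0$.

Conversely, let $\varepsilon\in E$ and put $u=D(a,\cdot)=D-D(\cdot,b)$. This function is continuous, takes values in $[0,D]$, and satisfies
$$u(y)-u(x)\le L(x,y).$$
For each $y\in(a,b)$, the two expressions for $u$ give equality for some pairs $(y^-,y)$ and $(y,y^+)$. These steps cost at most $D$. By (8), they lie in a fixed compact subset of $|t|<2\pi$.

Since $V(y)>0$, we have $y^+\ne a$ and $y^-\ne b$. By Lemma 3(2), $L(y,z)+L(z,b)<L(y,b)$ for $z$ slightly less than $b$. This excludes $y^+=b$. Likewise $y^-\ne a$.

Now
$$u(y^+)-L(\cdot,y^+)\ \le\ u\ \le\ u(y^-)+L(y^-,\cdot),$$
with equality at $y$. The outer functions have uniformly bounded second derivatives near $y$, so $u$ is locally $C^{1,1}$. The function $g=-u'$ satisfies
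$$g(y)=\partial_2S(y^-,y)=-\partial_1S(y,y^+).$$
Its graph is therefore invariant, and $\phi(y)=y^+$ is a homeomorphism of $(a,b)$.

Since $u(\phi(y))-u(y)\ge V(y)$ and $u$ is bounded, every orbit tends to $a$ backwards and to $b$ forwards. Thus $\phi(y)>y$, and $g$ tends to $0$ at both ends. By the stable manifold theorem, the graph is a common branch of the two saddles, and so is an analytic curve. Being locally Lipschitz, it has no vertical tangent. Hence $g$ is a connection.

**Step 3. Continuation in the energy.** On $[a,b]^2$, the function $L$ vanishes only at $(a,a)$ and $(b,b)$. These are nondegenerate minima, because $L\ge V(x)+V(y)$. Therefore $L_\varepsilon/L_{\varepsilon_0}\to1$ uniformly off these two points as $\varepsilon\to\varepsilon_0\in J$. So $\Delta_\varepsilon(\xi)$ is continuous in $\varepsilon$, and $E$ is closed in $J$.

Let $\varepsilon_0\in J$ be an accumulation point of $E$, and let $\phi$ be the map induced by its connection. Choose a compact interval $Y\subset(a,b)$ whose interior contains some interval $[x,\phi(x)]$.

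For $\varepsilon$ near $\varepsilon_0$, initial pieces of the two branches are the graphs of functions $g^u_\varepsilon$ on $[a,\max Y]$ and $g^s_\varepsilon$ on $[\min Y,b]$. By the analytic stable manifold theorem with parameters, these functions are jointly analytic in $(x,\varepsilon)$.

They agree on $Y$ when $\varepsilon\in E$. By the identity theorem, they agree on $Y$ for all $\varepsilon$ near $\varepsilon_0$. Since $Y$ contains a fundamental domain, they glue to a connection. Thus $E$ contains a neighbourhood of $\varepsilon_0$.

The set of accumulation points of $E$ in $J$ is consequently open and closed. By Proposition 6, $E$ contains no sufficiently small $\varepsilon$, so that set is empty. Hence $E\cap(0,\mu/(2h_1)]$ is finite for every $h_1>h_*$. Proposition 7 completes the proof. ∎
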